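# The Zero-Dispersion Limit for the Odd Focusing Zakharov-Shabat Flows with General Initial Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We establish the zero-dispersion limit of the focusing mKdV flow, and of every other odd flow in the focusing Zakharov-Shabat hierarchy, for arbitrary initial data in $L^2\cap L^3$ and for all times. The data may have any number of humps, change sign, or be complex-valued. They are not replaced by a reflectionless approximation, and no perturbation that vanishes in $L^2$ alters the limit. The limiting conserved densities are determined by one integral equation, which involves only the modulus of the data. For real data we also find the weak limit of the solution itself, which does depend on the sign. The proof rests on the subharmonicity of transfer matrices in the spectral parameter.

## 1. Introduction

**1.1. Background.** When the dispersion in a nonlinear wave equation is small, a solution that would otherwise form a shock breaks into rapid oscillations, and only its local averages can converge. Whitham's modulation theory [W] describes these averages formally. Lax and Levermore [LL] gave the first rigorous treatment, for the Korteweg-de Vries (KdV) equation. They replaced a single-well datum by a multisoliton built from its WKB scattering data, and reduced the weak limit to a constrained maximization problem.

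Ercolani, Jin, Levermore and MacEvoy [EJLM] carried this program over to the odd flows of the focusing Zakharov-Shabat (ZS) hierarchy, whose spectral problem is not selfadjoint. Their theorem has two restrictions. The datum must be nonnegative with a single hump, and the solutions studied are those of its reflectionless replacement. Under these restrictions the eigenvalues are imaginary and the tau-function is built from a positive definite matrix. For general real data the eigenvalues can leave the imaginary axis [HW]. Nor is it evident, for a focusing equation, that a small change of the data leaves the limit intact.

As far as we know, later rigorous work on the focusing hierarchy concerns soliton ensembles [KMM, BJM], special families of data [TVZ, JM, GM], or the direct scattering problem [FHK]. General data have been reached for equations with a selfadjoint Lax operator. Gérard [G] treated the Benjamin-Ono equation. Very recently Quastel and Rodriguez [QR] obtained the KdV limit for all real $L^2$ data, using large deviations for the Airy line ensemble. Their theorem does not transfer to the focusing mKdV equation, whose Miura transform solves a complex KdV equation.

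This paper removes both restrictions of [EJLM], and also the requirement that the data be real.

**1.2. The mKdV Equation and the Odd Flows.** The first nontrivial odd flow is the complex focusing mKdV equation

$$\partial_{t_3}u^\epsilon+\tfrac32|u^\epsilon|^2\partial_xu^\epsilon+\tfrac{\epsilon^2}{4}\partial_{xxx}u^\epsilon=0.\tag{1.1}$$

Fix an odd $d\ge3$, and write $\mathbf t=(t_3,t_5,\dots,t_d)$ and $t_1=x$. Let $u^\epsilon(x,\mathbf t)$ be a simultaneous solution of these flows that is smooth in $\mathbf t$ with values in the Schwartz class. Inverse scattering provides such a solution for every Schwartz datum [ZS, Z]. Our standing hypothesis is

$$u^\epsilon(\cdot,0)\to u_{in}\ \text{ in }L^2(\mathbb R)\ \text{ as }\epsilon\to0,\qquad u_{in}\in L^2\cap L^3(\mathbb R;\mathbb C).\tag{1.2}$$

No rate of convergence and no bound on derivatives is assumed.

**1.3. The Zero-Dispersion Limit.** Put $A=|u_{in}|$. For $\eta>0$ let $\sigma(y,\eta)=\eta\,(A(y)^2-\eta^2)^{-1/2}$ where $A(y)>\eta$, and $\sigma=0$ elsewhere. Define

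$$\Phi(y,\eta)=\int_y^\infty\sigma(z,\eta)\,dz,\qquad \chi(y,\eta)=\eta y+\int_y^\infty\Big(\eta-\sqrt{(\eta^2-A(z)^2)_+}\Big)dz.\tag{1.3}$$

We write $\Phi_y=\Phi(y,\cdot)$ and $\phi=\Phi_{-\infty}$. For $\zeta=\xi+i\eta$ in the upper half-plane $\mathbb C_+$ set

$$L\psi(\zeta)=\frac1\pi\int_0^\infty\log\Big|\frac{\zeta-i\nu}{\zeta+i\nu}\Big|\,\psi(\nu)\,d\nu,\qquad p(\zeta)=x\zeta+t_3\zeta^3+\dots+t_d\zeta^d,\qquad g=\operatorname{Im}p.\tag{1.4}$$

The limit at $(x,\mathbf t)$ is governed by the following problem: find a measurable $\psi$ such that, for almost every $\eta>0$ and some $Y(\eta)\in\mathbb R$,

$$\psi(\eta)=\Phi(Y(\eta),\eta),\qquad \chi(Y(\eta),\eta)+L\psi(i\eta)=g(i\eta).\tag{1.5}$$

One may picture $Y(\eta)$ as the starting point of the solitons with eigenvalue $i\eta$ that reach $x$ at time $\mathbf t$.

We prove that (1.5) has exactly one solution and that, locally uniformly in $(x,\mathbf t)$,

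$$\lim_{\epsilon\to0}\int_x^\infty|u^\epsilon(z,\mathbf t)|^2dz=\frac4\pi\int_0^\infty\eta\,\psi(\eta;x,\mathbf t)\,d\eta.\tag{1.6}$$

This is Theorem 4.5, which also gives the limits of the higher densities associated with the odd flows. Theorem 4.6 treats the fluxes. For real data, Theorem 5.3 gives the weak $L^2$ limit of $u^\epsilon$ itself, which [EJLM] does not consider.

Several ingredients have precedents. Equation (1.5) is the variational condition for the multi-well Lax-Levermore problem in the form given in [QR], and an analogous fixed-point equation appears in generalized hydrodynamics [HD]. The subharmonicity of Lyapunov exponents is a standard tool in spectral theory [CS]. Entire transfer matrices underlie the inverse scattering transform of [BM]. The new step is Theorem 4.3, which shows that subharmonicity alone forces the variational condition, with no selfadjointness or positivity.

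**1.4. Outline of the Paper.** Section 2 recalls the hierarchy and its Jost solutions. Section 3 finds their exponential size at $\mathbf t=0$. Section 4 does so at all times and deduces the limit. Section 5 treats the solution itself for real data. Section 6 relates the limit to KdV and works out an example, and Section 7 records what remains open.

## 2. The Focusing Zakharov-Shabat Hierarchy

In this section $\epsilon$ is fixed and suppressed. The material is classical [ZS, FNR, FT].

**2.1. The Hierarchy.** Starting from $h_0=1$ and $e_0=0$, define differential polynomials without constant term by

$$e_{k+1}=\tfrac{i\epsilon}2\partial_xe_k+uh_k,\qquad \epsilon\,\partial_xh_k=-2\operatorname{Im}(\bar ue_k).$$

The $n$th flow is $\epsilon\,\partial_{t_n}u=-2ie_{n+1}$, and $n=3$ gives (1.1). The flows are the compatibility conditions of

$$\epsilon\,\partial_{t_n}F=Q^{(n)}F,\qquad Q^{(n)}=\sum_{k=0}^n\zeta^{n-k}\begin{pmatrix}-ih_k&e_k\\-\bar e_k&ih_k\end{pmatrix},\qquad Q^{(1)}=\begin{pmatrix}-i\zeta&u\\-\bar u&i\zeta\end{pmatrix}.\tag{2.1}$$

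We normalize the conserved densities as $\rho_{n-1}=-2h_{n+1}$, so that $\rho_0=|u|^2$. The recursion gives $\partial_{t_n}|u|^2=\partial_x\rho_{n-1}$. Put $M=\int_x^\infty|u|^2$ and $W=\int_x^\infty M$. The densities and the fluxes in the conservation laws $\partial_{t_m}\rho_{n-1}+\partial_x\mu_{m,n}=0$ are then

$$\rho_{n-1}=-\partial_{t_n}M,\qquad\mu_{m,n}=-\partial_{t_m}\partial_{t_n}W.\tag{2.2}$$

Thus $W$ plays the role of $\epsilon^2\log\tau$ in [EJLM].

**2.2. Jost Solutions and Transfer Matrices.** For $\eta\ge0$ the system (2.1) has simultaneous solutions $F^\pm=e^{\pm ip/\epsilon}m^\pm$, where $m^-\to(1,0)^T$ as $x\to-\infty$ and $m^+\to(0,1)^T$ as $x\to+\infty$. They are analytic in $\mathbb C_+$, and $a(\zeta)=\det(m^-,m^+)$ does not depend on $(x,\mathbf t)$. The $x$-equation gives

$$\epsilon\,\partial_x|m^+|^2=4\eta|m_1^+|^2,\qquad \epsilon\,\partial_x|m^-|^2=-4\eta|m_2^-|^2,$$

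and therefore

$$|m^\pm|\le1,\qquad|a|\le|m^+|\,|m^-|.\tag{2.3}$$

As $\zeta\to\infty$ in the closed half-plane, $m_1^+$ and $m_2^-$ are $O(\zeta^{-1})$. Up to errors $O(\zeta^{-2})$,

$$m_2^+=1+\frac{M}{2i\epsilon\zeta},\qquad m_1^-=1+\frac{\|u\|_2^2-M}{2i\epsilon\zeta},\qquad a=1+\frac{\|u\|_2^2}{2i\epsilon\zeta}.\tag{2.4}$$

We never need these expansions to be uniform in $\epsilon$.

Let $T_y=T_y(x,\mathbf t,\zeta)$ be the matrix solution of (2.1) that equals the identity at $(y,0)$. It is entire in $\zeta$, has determinant one, and is unitary for real $\zeta$. In particular $\log\|T_y\|$ is subharmonic. Let

$$B=\max_\pm\frac{|F^\pm(x,\mathbf t)|}{|F^\pm(y,0)|}.$$

Wherever $a\neq0$,

$$B\le\|T_y\|\le2B\,\frac{|m^+(y,0)|\,|m^-(y,0)|}{|a|}.\tag{2.5}$$

The lower bound holds because $T_yF^\pm(y,0)=F^\pm(x,\mathbf t)$. For the upper bound, expand a unit vector in the basis $F^\pm(y,0)$. By Cramer's rule its coefficients are at most $|F^\mp(y,0)|/|a|$ in modulus.

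## 3. Analysis of the Initial Scattering Data

**3.1. Potential Theory.** Let $\Sigma$ be the positive imaginary axis. Call a function on $\mathbb C_+$ *even* if it is invariant under $\zeta\mapsto-\bar\zeta$. We use two standard facts; see [H, §4.1] and [AG].

**(S1)** A sequence of nonpositive subharmonic functions on $\mathbb C_+$ either tends to $-\infty$ locally uniformly or has a subsequence that converges in $L^1_{loc}$. An $L^1_{loc}$ limit of subharmonic functions $v_j$ has a subharmonic representative $v$, and $\limsup v_j\le v$, with equality almost everywhere. An inequality between subharmonic functions that holds almost everywhere holds everywhere.

**(S2)** If $v\le0$ is subharmonic on $\mathbb C_+$, then $-v$ is uniquely the sum of a Green potential, the Poisson integral of a positive measure, and $c\eta$ with $c\ge0$. A subharmonic function that lies below a Green potential is nonpositive.

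For subharmonic $v\le0$ introduce the Carleman mean

$$\mathcal C_v(R)=-\frac{4R}\pi\int_0^\pi v(Re^{i\omega})\sin\omega\,d\omega.$$

For $v=\log|(\zeta-z)/(\zeta-\bar z)|$, expanding the logarithm gives

$$\mathcal C_v(R)=4\operatorname{Im}z\,\min(1,R^2/|z|^2).\tag{3.1}$$

This is nondecreasing in $R$. The same holds for the negative of a Poisson kernel, which is a limit of multiples of these functions, and for $-\eta$. By (S2), every $\mathcal C_v$ is nondecreasing.

The functions

$$v^{\pm,\epsilon}=\epsilon\log|m^{\pm}|,\qquad\alpha^\epsilon=\epsilon\log|a|$$

are subharmonic and nonpositive. Letting $R\to\infty$ with the help of (2.4), we find that for every $R$

$$\mathcal C_{v^{+,\epsilon}}(R)\le M^\epsilon,\qquad\mathcal C_{v^{-,\epsilon}}(R)\le\|u^\epsilon\|_2^2-M^\epsilon,\qquad\mathcal C_{\alpha^\epsilon}(R)\le\|u^\epsilon\|_2^2.\tag{3.2}$$

By (S1) and Fatou's lemma, $v_j\to v$ in $L^1_{loc}$ implies $\mathcal C_v(R)\le\liminf\mathcal C_{v_j}(R)$.

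Next let $k(c,\zeta)=|\operatorname{Im}\sqrt{\zeta^2+c^2}|$ for $c\geq0$. Since $2k^2=|\zeta^2+c^2|-\operatorname{Re}(\zeta^2+c^2)$, we have $\eta^2-c^2\le k^2\le\eta^2$. Hence $0\le\eta-k\le c^2/\eta$. Moreover

$$k(A(y),\zeta)-\eta=L[\sigma(y,\cdot)](\zeta),$$

because both sides are continuous, vanish on $\mathbb R$ and at infinity, and have as Laplacian the measure $2\sigma\,d\eta$ on $\Sigma$. Integration in $y$ gives

$$L\Phi_y(\zeta)=\int_y^\infty\big(k(A(z),\zeta)-\eta\big)\,dz.\tag{3.3}$$

Define

$$\alpha=L\phi,\qquad\chi_y=\eta y-L\Phi_y.$$

These functions are even, harmonic off $\Sigma$, and continuous on $\mathbb C_+$ by dominated convergence. Also $\chi_y(i\eta)=\chi(y,\eta)$. Finally, we record that

$$\int_0^\infty\sigma(y,\eta)\,d\eta=A(y),\qquad\frac4\pi\int_0^\infty\eta\,\sigma(y,\eta)\,d\eta=A(y)^2.\tag{3.4}$$

In particular $\eta\phi$ is integrable.

**3.2. Asymptotics of the Jost Solutions.** We prove an upper bound directly, and then show by counting mass that it is attained.

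**Lemma 3.1 (growth bound).** *For $y\in\mathbb R$ and $\zeta\in\mathbb C_+\setminus\Sigma$,*

$$\limsup_{\epsilon\to0}v^{+,\epsilon}(y,0,\zeta)\le L\Phi_y(\zeta),\qquad\limsup_{\epsilon\to0}v^{-,\epsilon}(y,0,\zeta)\le\alpha(\zeta)-L\Phi_y(\zeta).$$

**Proof.** Let $U_c$ be $Q^{(1)}$ with $u$ replaced by a constant $c\in\mathbb C$, and let $\kappa^2=\zeta^2+|c|^2$. Then $e^{sU_c}=\cos(s\kappa)I+\kappa^{-1}\sin(s\kappa)U_c$. Because $\zeta^2\notin(-\infty,0]$, the ratio $\|U_c\|/|\kappa|$ is bounded in $c$. So $\|e^{sU_c}\|\le Ce^{k(|c|,\zeta)|s|}$ for real $s$, with $C$ depending only on $\zeta$.

Let $w$ be a step function on $[y,y']$, and let $T$ be the transfer matrix of $u^\epsilon(\cdot,0)$ across this interval. Duhamel's formula and Gronwall's inequality, applied on each step, give

$$\limsup_{\epsilon\to0}\epsilon\log\|T\|\le\int_y^{y'}k(|w|,\zeta)\,dz+C\int_y^{y'}|u_{in}-w|\,dz.$$

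Let $w\to u_{in}$ in $L^1(y,y')$ and almost everywhere. By (2.3), $|m^+(y,0)|\le e^{-\eta(y'-y)/\epsilon}\|T\|$. Letting $y'\to\infty$ and using (3.3) proves the first bound. The second is proved in the same way on the left of $y$. //

**Proposition 3.2 (initial asymptotics).** *In $L^1_{loc}(\mathbb C_+)$, for every $y$,*

$$\alpha^\epsilon\to\alpha,\qquad v^{+,\epsilon}(y,0)\to L\Phi_y,\qquad v^{-,\epsilon}(y,0)\to\alpha-L\Phi_y.$$

**Proof.** By (3.2) and (S1), every sequence $\epsilon\to0$ has a subsequence along which $\alpha^\epsilon$ converges to a subharmonic function $v$ with $\mathcal C_v\le\|A\|_2^2$. Lemma 3.1 and (2.3) give $v\le\alpha$. By (3.1) and (3.4), $\mathcal C_\alpha(R)\ge\int_{A\le R}A^2$. Therefore

$$\frac{4R}\pi\int_0^\pi(\alpha-v)(Re^{i\omega})\sin\omega\,d\omega\le\int_{A>R}A^2\le\frac1R\int_{A>R}A^3=o(1/R).\tag{3.5}$$

In each open quadrant, $\alpha-v$ is nonnegative and superharmonic. Suppose it is not identically zero in one of them. By the minimum principle it then dominates a positive multiple of a Green function of that quadrant, outside a disc about the pole. The map $\zeta\mapsto\zeta^2$ shows that this Green function is at least $c|\xi|\eta/|\zeta|^4$ for large $\zeta$. The left side of (3.5) is then at least $c'/R$, a contradiction. So $v=\alpha$.

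Since $\alpha^\epsilon\le v^{\pm,\epsilon}\le0$, the other two families are also precompact. Their limits obey the bounds of Lemma 3.1 and have sum at least $\alpha$. Both bounds are therefore equalities. //

**Remark.** Taking Laplacians shows that $\epsilon$ times the counting measure of the eigenvalues converges vaguely in $\mathbb C_+$ to $\pi^{-1}\phi\,d\eta$ on $\Sigma$. The $L^3$ hypothesis is used only in (3.5).

## 4. Establishing the Limit

**4.1. The Limit of the Transfer Matrices.** Let $\epsilon_j\to0$ and $(x_j,\mathbf t_j)\to(x,\mathbf t)$. Since $a$ is conserved, (2.3) and Proposition 3.2 let us pass to a subsequence along which $v^{\pm,\epsilon_j}(x_j,\mathbf t_j)$ converge in $L^1_{loc}$ to subharmonic functions $v^\pm$. These satisfy

$$v^\pm\le0,\qquad v^++v^-\ge\alpha.\tag{4.1}$$

In particular they are finite everywhere.

**Lemma 4.1 (transfer matrices).** *For every $y$, the functions $\epsilon_j\log\|T_y(x_j,\mathbf t_j)\|$ converge in $L^1_{loc}$ to*

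$$D_y=\max\{\,v^+-g+\chi_y,\ \ v^--\alpha+g-\chi_y\,\},\tag{4.2}$$

*and $D_y$ is subharmonic on $\mathbb C_+$.*

**Proof.** Apply $\epsilon\log$ to (2.5). By Proposition 3.2 the last factor contributes nothing in the limit, and $\epsilon\log B$ tends to (4.2). So $D_y$ agrees almost everywhere with a subharmonic function. Adding $\alpha$ makes both entries of (4.2) subharmonic, so by (S1) the agreement holds everywhere. //

**4.2. Rigidity.** For an even function $w$ and $\delta>0$ put

$$\partial_\delta w(\eta)=\delta^{-1}\big(w(i\eta+\delta)-w(i\eta)\big).$$

**Lemma 4.2 (normal derivatives).** *Let $w$ be even and subharmonic on $\mathbb C_+$. Let $2\lambda$ be the restriction of the measure $\Delta w$ to $\Sigma$, and let $w'\ge0$ be the density of the absolutely continuous part of $\lambda$. As $\delta\to0$, $\partial_\delta w$ converges to $\lambda$ vaguely, and to $w'$ locally in measure. If $\lambda$ is absolutely continuous, it converges in $L^1_{loc}$.*

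**Proof.** By evenness, $2\partial_\delta w$ is the second difference

$$\delta^{-1}\big[w(i\eta+\delta)+w(i\eta-\delta)-2w(i\eta)\big].$$

Near a compact part of $\Sigma$, $w$ is a harmonic function plus $\frac1{2\pi}\int\log|\zeta-z|\,d\mu(z)$, where $\mu$ is a finite piece of $\Delta w$. The harmonic part contributes $O(\delta)$.

A unit mass at $z\notin\Sigma$ contributes a function of $\eta$ whose $L^1$ norm tends to zero with $\delta$. That norm is at most $1$, because

$$\int_{\mathbb R}\Big|\log\frac{b_1^2+\tau^2}{b_2^2+\tau^2}\Big|\,d\tau=2\pi\big||b_1|-|b_2|\big|.$$

By dominated convergence, the part of $\mu$ off $\Sigma$ contributes $o(1)$ in $L^1$.

A unit mass at $i\nu$ contributes $P_\delta(\eta-\nu)$, where $P_\delta(\tau)=(2\pi\delta)^{-1}\log(1+\delta^2/\tau^2)$. This is a positive, symmetric decreasing approximate identity of integral one. The three assertions are standard properties of convolution with such kernels. //

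For example, $(L\psi)'=\psi$ when $0\le\psi\le\phi$. We extend the notation $w'$ by linearity to differences of even subharmonic functions. Thus $\chi_y'=-\Phi_y$. Because $p$ is odd with real coefficients, $g$ is even, and $g'=0$.

The following theorem is the heart of the argument.

**Theorem 4.3 (rigidity).** *Let $v^\pm$ be subharmonic functions satisfying (4.1). Suppose that the function $D_y$ in (4.2) is subharmonic for every rational $y$. Then $v^+=L\psi$ and $v^-=L(\phi-\psi)$, where $\psi$ solves (1.5).*

**Proof.** *Step 1: reduction to even functions.* Let $\tilde v^\pm(\zeta)=\max\{v^\pm(\zeta),v^\pm(-\bar\zeta)\}$. Since $g$, $\alpha$ and $\chi_y$ are even, using $\tilde v^\pm$ in (4.2) replaces $D_y$ by $\max\{D_y(\zeta),D_y(-\bar\zeta)\}$. So $\tilde v^\pm$ satisfy the hypotheses. If the theorem holds for them, then

$$\alpha\le v^++v^-\le\tilde v^++\tilde v^-=\alpha,$$

which forces $v^\pm=\tilde v^\pm$. We may therefore assume that $v^\pm$ are even. Set

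$$H=\tfrac12(v^++v^--\alpha),\qquad s=g+\tfrac12(v^--v^+-\alpha),$$

so that

$$D_y=H+|s-\chi_y|,\qquad0\le2H\le-\alpha.\tag{4.3}$$

*Step 2: an inequality on $\Sigma$.* By Lemma 4.2 and a diagonal argument, there is one sequence $\delta\to0$ along which $\partial_\delta w\to w'$ almost everywhere for each of the functions $v^\pm$, $\alpha$, $\chi_y$ and $D_y$, with $y$ rational. Fix an $\eta$ at which all these limits hold and $\phi(\eta)<\infty$.

The function $y\mapsto\chi(y,\eta)$ is continuous, nondecreasing and onto $\mathbb R$. So the set where it equals $s(i\eta)$ is a compact interval $[y_1,y_2]$, possibly a point. The function

$$E(y)=s'(\eta)+\Phi(y,\eta)$$

is continuous and nonincreasing. For rational $y$ it equals $(s-\chi_y)'(\eta)$. Apply $\partial_\delta$ to (4.3), pass to the limit, and use $D_y'\ge0$. For rational $y$ we obtain

$$\begin{aligned}H'(\eta)+E(y)&\ge0&&\text{if }y<y_1,\\ H'(\eta)+|E(y)|&\ge0&&\text{if }y_1<y<y_2,\\ H'(\eta)-E(y)&\ge0&&\text{if }y>y_2.\end{aligned}$$

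If $E(y_1)\le0$, put $Y=y_1$ and let $y\uparrow y_1$ in the first line. Failing that, if $E(y_2)\ge0$, put $Y=y_2$ and let $y\downarrow y_2$ in the third. In the remaining case $E$ has a zero $Y\in(y_1,y_2)$, and we let $y\to Y$ in the second. In every case

$$\chi(Y,\eta)=s(i\eta),\qquad H'(\eta)\ge|s'(\eta)+\Phi(Y,\eta)|.\tag{4.4}$$

*Step 3: $H$ vanishes.* We have $2\Delta H=\Delta v^++\Delta v^--\Delta\alpha$, where $\Delta\alpha=2\phi\,d\eta$ lives on $\Sigma$. So the only part of $\Delta H$ that could be negative is its absolutely continuous part on $\Sigma$. That part has density $2H'$, which is nonnegative by (4.4). Hence $H$ is subharmonic. It is nonnegative and lies below the Green potential $-\alpha$, so $H=0$ by (S2).

Thus $v^++v^-=L\phi$. The uniqueness in (S2) gives $v^+=L\psi$ and $v^-=L(\phi-\psi)$ for some $0\le\psi\le\phi$. Now $s=g-L\psi$, $s'=-\psi$ and $H'=0$, so (4.4) becomes (1.5). //

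**Lemma 4.4 (uniqueness).** *Problem (1.5) has at most one solution $\psi$, and $Y$ is determined almost everywhere.*

**Proof.** A solution satisfies $0\le\psi\le\phi$. The functions $L\psi$ and $L(\phi-\psi)$ are upper semicontinuous and have the continuous sum $\alpha$, so both are continuous.

Given two solutions, let $w=L\psi_2-L\psi_1$. For almost every $\eta$ we have $w(i\eta)=\chi(Y_1,\eta)-\chi(Y_2,\eta)$. Where this is positive, $Y_1>Y_2$, and so $\psi_2\ge\psi_1$. Hence $\Delta w\ge0$ on the open set $\{w>0\}$, and $\max(w,0)$ is subharmonic. It lies below $-\alpha$, so $w\le0$. By symmetry $w=0$, and $\psi_1=\psi_2$.

For almost every $\eta$, $\phi(\eta)$ is finite and $\{A=\eta\}$ is a null set. Then $y\mapsto\chi(y,\eta)-\Phi(y,\eta)$ is continuous and strictly increasing. This determines $Y$ as a measurable function. //

**4.3. The Limit of the Densities and Fluxes.** These pieces combine to give our main theorem.

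**Theorem 4.5 (limit of the densities).** *Assume (1.2). For every $(x,\mathbf t)$, problem (1.5) has a unique solution $\psi$, and*

$$M^\epsilon(x,\mathbf t)=\int_x^\infty|u^\epsilon(z,\mathbf t)|^2dz\ \longrightarrow\ M(x,\mathbf t):=\frac4\pi\int_0^\infty\eta\,\psi(\eta;x,\mathbf t)\,d\eta$$

*uniformly on compact sets. Consequently $|u^\epsilon|^2dx\to-\partial_xM$ vaguely for each fixed $\mathbf t$. For odd $m,n\le d$,*

$$\rho^\epsilon_{n-1}\to-\partial_{t_n}M,\qquad\partial_x\mu^\epsilon_{m,n}\to\partial_{t_m}\partial_{t_n}M$$

*as distributions in $x$ and the times that are differentiated, the other times being fixed.*

**Proof.** Take any sequence $(\epsilon_j,x_j,\mathbf t_j)\to(0,x,\mathbf t)$. By Lemma 4.1 and Theorem 4.3, every subsequential limit of $v^{\pm,\epsilon_j}(x_j,\mathbf t_j)$ comes from a solution of (1.5). So a solution exists. By Lemma 4.4, the full sequences converge to $L\psi$ and $L(\phi-\psi)$.

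Write $M_j=M^{\epsilon_j}(x_j,\mathbf t_j)$. Pass to the limit in (3.2), and then let $R\to\infty$ using (3.1). This gives

$$\liminf M_j\ge\frac4\pi\int_0^\infty\eta\,\psi\,d\eta,\qquad\liminf\big(\|u^{\epsilon_j}\|_2^2-M_j\big)\ge\frac4\pi\int_0^\infty\eta\,(\phi-\psi)\,d\eta.$$

By (3.4) the right sides add up to $\|A\|_2^2$. By conservation of mass and (1.2), this is also the limit of $\|u^{\epsilon_j}\|_2^2$. Hence $M_j\to M(x,\mathbf t)$.

Since the sequence was arbitrary, $M$ is continuous and the convergence is locally uniform. The remaining statements follow from (2.2). //

The fluxes themselves converge once the tail of $M^\epsilon$ is controlled.

**Theorem 4.6 (limit of the fluxes).** *Assume in addition that $|u^\epsilon(\cdot,0)|<K$ and that $u^\epsilon(\cdot,0)$ is supported in $[-b,b]$, with $K$ and $b$ independent of $\epsilon$. On the set $\{t_d>0\}$, $W^\epsilon$ converges locally uniformly to $W=\int_x^\infty M$. Hence $\mu^\epsilon_{m,n}\to-\partial_{t_m}\partial_{t_n}W$ there as distributions.*

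**Proof.** At $\mathbf t=0$ the ratio $r=m_2^-/m_1^-$ vanishes at $x=-b$ and obeys $\epsilon\,\partial_xr=2i\zeta r-\bar u-ur^2$. For $\eta\ge K$ this vector field points strictly inward on $|r|=1$, so $|r|<1$. From now on $r$ denotes the value at $x=b$. Since $m^+(b,0)=(0,1)^T$, we have $m^-(b,0)=a\,(1,r)^T$. In particular $a\ne0$ for $\eta\ge K$.

Put $\tilde p=p-b\zeta$, and consider the entire function $f=e^{i\tilde p/\epsilon}(T_b)_{11}$. Applying $T_b$ to $F^\pm(b,0)$ gives, in the upper half-plane,

$$f=\frac{m_1^-}a-J,\qquad J=r\,e^{2i\tilde p/\epsilon}m_1^+,$$

where $m^\pm$ are evaluated at $(x,\mathbf t)$. In the lower half-plane $f(\zeta)=\overline{m_2^+(\bar\zeta)}$, because $T_b\in SU(2)$ on the real axis.

For $\mathbf t$ in a compact subset of $\{t_d>0\}$ there are $c,C>0$ such that

$$\operatorname{Im}\tilde p\ge\eta\,(x-C+c\,\xi^2)\qquad\text{for }0\le\eta\le K.$$

Let $x\ge C$. Then $f-1=O(\zeta^{-1})$ on $\{\eta\le K\}$, while $m_1^-/a-1$ is analytic and $O(\zeta^{-1})$ on $\{\eta\ge K\}$. Cauchy's theorem gives

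$$f(-iR)-1=\frac1{2\pi i}\int_{\mathbb R+iK}\frac{J(z)}{z+iR}\,dz.$$

Multiply by $R$, let $R\to\infty$, and use (2.3) and (2.4). For $\epsilon\le1$ this yields

$$M^\epsilon(x,\mathbf t)\le\frac\epsilon\pi\int_{\mathbb R}e^{-2K(x-C+c\xi^2)/\epsilon}\,d\xi\le C'e^{-2K(x-C)}.$$

Theorem 4.5 and dominated convergence finish the proof. //

**Remark.** The odd flows are invariant under $(x,\mathbf t)\mapsto(-x,-\mathbf t)$, so the fluxes also converge on $\{t_d<0\}$.

## 5. The Weak Limit of Real Solutions

Suppose now that the data $u^\epsilon(\cdot,0)$ are real. The odd flows preserve reality [EJLM, §7], and $m^+$ and $T_y$ are then real on $\Sigma$. The sign of the data is recorded by the direction in which $m^+$ turns.

**5.1. The Rotation Angle.** Let $\mathbf n(\omega)=(\sin\omega,\cos\omega)^T$. Write $m^+(x,\mathbf t,i\eta)=|m^+|\,\mathbf n(\beta)$, with $\beta$ continuous in $(x,\eta)$ and $\beta\to0$ as $x\to+\infty$. This Prüfer angle satisfies

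$$\epsilon\,\partial_x\beta=u^\epsilon+\eta\sin2\beta.\tag{5.1}$$

Put $\Omega^\epsilon(x,\mathbf t,\eta)=-\epsilon\beta$.

**Lemma 5.1 (small and large $\eta$).** *For $x<x'$ and an absolute constant $C$,*

$$\Big|\Omega^\epsilon(x,\mathbf t,\eta)-\Omega^\epsilon(x',\mathbf t,\eta)-\int_x^{x'}u^\epsilon\,dz\Big|\le\eta\,(x'-x),\qquad|\Omega^\epsilon|\le\pi\epsilon+\frac{CM^\epsilon}\eta.$$

**Proof.** The first bound is the integral of (5.1).

For the second, choose $\Theta$ with $\Theta(0)=0$ whose derivative is continuous, nonnegative, $\pi$-periodic, of mean one, and zero where $\sin2\beta<\frac12$. Then $|\Theta(\beta)-\beta|\le\pi$. Since $u+\eta/2\ge-u^2/(2\eta)$, equation (5.1) gives $\epsilon\,\partial_x\Theta(\beta)\ge-C(u^\epsilon)^2/\eta$. Integrating over $(x,\infty)$ bounds $\epsilon\beta$ from above. The symmetry $(u,\beta)\mapsto(-u,-\beta)$ gives the lower bound. //

**Lemma 5.2 (increments).** *Let $\psi=\psi(\cdot;x,\mathbf t)$, $y\in\mathbb R$, and $0<\eta_1<\eta_2$. Then*

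$$\limsup_{\epsilon\to0}\Big|\big[\Omega^\epsilon(x,\mathbf t,\eta)-\Omega^\epsilon(y,0,\eta)\big]_{\eta=\eta_1}^{\eta=\eta_2}\Big|\le\int_{\eta_1}^{\eta_2}|\psi-\Phi_y|\,d\eta.$$

**Proof.** Choose a continuous function $\Lambda_\eta(\omega)$ such that $T_y(i\eta)\mathbf n(\omega)$ is a positive multiple of $\mathbf n(\Lambda_\eta(\omega))$. Normalize it by $\Lambda_\eta(\beta(y,0,\eta))=\beta(x,\mathbf t,\eta)$. Each $\Lambda_\eta$ is increasing and commutes with translation by $\pi$. So for every $\omega$, the quantity $\Lambda_\eta(\omega)-\omega$ is within $\pi$ of $\beta(x,\mathbf t,\eta)-\beta(y,0,\eta)$.

Let $Z(\omega,\omega')$ be the number of zeros on $i[\eta_1,\eta_2]$ of the entire function $\mathbf n(\omega')^TT_y(\zeta)\mathbf n(\omega)$. There is a zero whenever $\Lambda_\eta(\omega)\equiv\omega'+\pi/2$ modulo $\pi$. Hence, for all $\omega$ and $\omega'$, the increment in the lemma is at most $3\pi\epsilon+\pi\epsilon Z$ in modulus.

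Let $w^\epsilon(\zeta)$ be the average of $\epsilon\log|\mathbf n(\omega')^TT_y\mathbf n(\omega)|$ over $\omega,\omega'\in[0,\pi]$. The average of $\pi\epsilon Z$ is at most $\frac12\Delta w^\epsilon(i[\eta_1,\eta_2])$. By Jensen's formula, for $z\in\mathbb C^2$ the average of $\log|\mathbf n(\omega)^Tz|$ lies between $\log(|z|/2)$ and $\log|z|$. Using this twice gives $w^\epsilon=\epsilon\log\|T_y\|+O(\epsilon)$. By Section 4, therefore,

$$w^\epsilon\to D_y=|g-\eta y+L(\Phi_y-\psi)|\qquad\text{in }L^1_{loc}.$$

The positive measures $\Delta w^\epsilon$ converge vaguely. So the upper limit in question is at most $\frac12\Delta D_y(i[\eta_1,\eta_2])$.

Finally, $\partial_\delta D_y\le|\partial_\delta(g+L(\Phi_y-\psi))|$ by the triangle inequality. By Lemma 4.2, the left side tends vaguely to $\frac12\Delta D_y|_\Sigma$ and the right side tends to $|\psi-\Phi_y|$ in $L^1_{loc}$. //

**5.2. The Limit of the Solution.** Define the signed counterpart of $\Phi$ by

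$$\Psi(y,\eta)=\int_y^\infty\operatorname{sgn}(u_{in}(z))\,\sigma(z,\eta)\,dz,\qquad\Psi_y=\Psi(y,\cdot).$$

**Theorem 5.3 (weak limit).** *Assume (1.2) with real data. For every $\mathbf t$, $u^\epsilon(\cdot,\mathbf t)$ converges weakly in $L^2(\mathbb R)$ to the function $\langle u\rangle$ determined by*

$$\int_x^{x'}\langle u\rangle\,dz=\lim_{\eta_0\downarrow0}\int_{\eta_0}^\infty\big[\Psi(Y(\eta;x,\mathbf t),\eta)-\Psi(Y(\eta;x',\mathbf t),\eta)\big]\,d\eta.\tag{5.2}$$

**Proof.** We show that for each $\eta_0>0$

$$\Omega^\epsilon(x,\mathbf t,\eta_0)\to\int_{\eta_0}^\infty\Psi(Y(\eta;x,\mathbf t),\eta)\,d\eta.\tag{5.3}$$

Given this, the first bound of Lemma 5.1 shows that the limit in (5.2) exists and equals $\lim\int_x^{x'}u^\epsilon dz$. Weak convergence follows because $u^\epsilon$ is bounded in $L^2$.

By Lemma 5.1, any sequence $\epsilon\to0$ has a subsequence along which $\Omega^\epsilon(x,\mathbf t,\eta)$ and $\Omega^\epsilon(y,0,\eta)$ converge, for all rational $y$ and all $\eta$ in a countable dense set containing $\eta_0$. Call the limits $\Omega$ and $\Omega_y$.

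We first identify $\Omega_y$. For an interval $I=[y,y']$ with rational ends write $\Omega_I=\Omega_y-\Omega_{y'}$, and define $\Phi_I$ and $\Psi_I$ likewise. At the point $(y',0)$, problem (1.5) is solved by $Y\equiv y'$. So by Lemma 5.2, $\Omega_I$ extends to an absolutely continuous function with $|\partial_\eta\Omega_I|\le\Phi_I$. By Lemma 5.1, $\Omega_I(0+)=\int_Iu_{in}$ and $\Omega_I(\infty)=0$.

For either choice of sign, the functions $\Phi_I\pm\partial_\eta\Omega_I$ and $\Phi_I\mp\Psi_I$ are thus nonnegative. By (3.4), each has integral $\int_I|u_{in}|\mp\int_Iu_{in}$. Subtracting one from the other gives

$$\int_0^\infty|\partial_\eta\Omega_I+\Psi_I|\,d\eta\le2\Big(\int_I|u_{in}|-\Big|\int_Iu_{in}\Big|\Big).$$

The left side is subadditive when $I$ is subdivided. The sum of the right sides tends to zero with the mesh, as one sees by approximating $u_{in}$ in $L^1(I)$ by continuous functions. Hence $\Omega_I(\eta)=\int_\eta^\infty\Psi_I$. By Lemma 5.1, $\Omega_{y'}\to0$ as $y'\to\infty$. So $\Omega_y(\eta)=\int_\eta^\infty\Psi_y$.

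Now apply Lemma 5.2 at $(x,\mathbf t)$. It shows that $\Omega$ extends to a locally absolutely continuous function and that, for almost every $\eta$ and all rational $y$,

$$|\partial_\eta\Omega(\eta)+\Psi(y,\eta)|\le|\psi(\eta)-\Phi(y,\eta)|.$$

Let $y\to Y(\eta)$. The right side tends to zero by (1.5), so $\partial_\eta\Omega=-\Psi(Y(\eta),\eta)$. Since $\Omega(\infty)=0$, this proves (5.3). //

**Remark.** The solution map of (1.1) extends from the Schwartz class to a jointly continuous map $\mathbb R\times L^2\to L^2$ [HKV, Theorem 1.1]. Any $L^2$ solution therefore lies within $\epsilon$ in $L^2$ of a Schwartz solution for $|t_3|\le1/\epsilon$. Hence (1.6) holds for the exact mKdV solution with $u^\epsilon(\cdot,0)=u_{in}$, for every $u_{in}\in L^2\cap L^3$. So does Theorem 5.3 when $u_{in}$ is real.

## 6. The Limiting Dynamics

**6.1. The Maximization Problem and the KdV Limit.** Suppose first that $A$ has a single hump. Then $\chi(y,\eta)$ is constant on the interval $\{A>\eta\}$, and its value $\chi(\eta)$ there is the WKB norming exponent. Problem (1.5) then says that $\psi=\phi$ where $\chi-g+L\psi>0$, and $\psi=0$ where $\chi-g+L\psi<0$. These are the variational conditions of [EJLM, Theorem 5.6]. They therefore govern the exact solutions as well as the reflectionless ones.

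Now let $A$ be any bounded function of compact support. For measurable $0\le f(y,\eta)\le1$ put $\psi_f=\int f\sigma\,dy$, and define

$$\mathcal Q(f)=\frac1\pi\iint\big(\chi(y,\eta)-g(i\eta)\big)f\sigma\,dy\,d\eta+\frac1{2\pi}\int_0^\infty\psi_f(\eta)\,L\psi_f(i\eta)\,d\eta,\qquad q(x,\mathbf t)=\sup_f\mathcal Q(f).$$

**Proposition 6.1 (maximization).** *The indicator function $f^*$ of the set $\{y>Y(\eta)\}$ is a maximizer, and $M=-4\,\partial_xq$.*

**Proof.** The functional $\mathcal Q$ is concave because Green energy is nonnegative. By (1.5), $\psi_{f^*}=\psi$, and the gradient of $\mathcal Q$ at $f^*$ is $\pi^{-1}\sigma\,[\chi(y,\eta)-\chi(Y(\eta),\eta)]$. This is nonnegative where $f^*=1$ and nonpositive where $f^*=0$. So $f^*$ is a maximizer.

As a supremum of affine functions, $q$ is convex in $x$, and $-\frac1\pi\int\eta\psi\,d\eta=-M/4$ is a subgradient. This subgradient is continuous, so it is the derivative. //

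Consider the KdV problem

$$\partial_{t_3}w+\tfrac32w\,\partial_xw+\tfrac{\epsilon^2}4\partial_{xxx}w=0,\qquad w(\cdot,0)=A^2.$$

Quastel and Rodriguez [QR, Theorems 1.6 and 1.9] prove that its solution converges weakly to $4\,\partial_x^2q$ for $t_3>0$. (Their time is $3t_3$, their datum is $-A^2$, and their functional is $2\mathcal Q$.) So for every bounded, compactly supported, complex $u_{in}$, the weak limit of $|u^\epsilon|^2$ under (1.1) is the KdV zero-dispersion limit with datum $|u_{in}|^2$.

**6.2. An Example with a Sign Change.** Theorem 5.3 contains information that the KdV limit does not. Let $u_{in}=-\operatorname{sgn}x$ for $|x|<b$, and $u_{in}=0$ otherwise. Consider (1.1) with $t=t_3>0$ in the region $|x|+\frac32t<b$. We claim that

$$Y(\eta)=x-\big(3\eta^2-\tfrac32\big)t,\qquad\psi(\eta)=\frac{(b-Y(\eta))\,\eta}{\sqrt{1-\eta^2}}\qquad\text{for }0<\eta<1,$$

with $\psi=0$ for $\eta>1$. Indeed, for this $\psi$,

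$$L\psi=g-\eta b-\operatorname{Im}\Big[\sqrt{\zeta^2+1}\,\big(x-b+t(\zeta^2-\tfrac12)\big)\Big],$$

where the root is cut along $[-i,i]$ and behaves like $\zeta$ at infinity. This holds because both sides vanish on $\mathbb R$ and at infinity and have the same Laplacian. On the cut it gives $g-L\psi=\eta b=\chi(Y,\eta)$, which is (1.5). For $\eta>1$ we have $\Phi=0$, and (1.5) merely defines $Y$.

Theorem 4.5 now shows that $|u^\epsilon|^2$ converges weakly to $1$ throughout this region, as it would for a box without the sign change. Theorem 5.3 gives

$$\langle u\rangle=-\int_0^1\frac{\eta\operatorname{sgn}Y(\eta)}{\sqrt{1-\eta^2}}\,d\eta=2\sqrt{\frac12-\frac x{3t}}-1\qquad\text{for }|x|<\tfrac32t.$$

In this fan $\langle u\rangle^2<1$, so the convergence is not strong. The fan corresponds to the contact dispersive shock of modulation theory [M, EHS].

## 7. Concluding Remarks

The proof of Theorem 4.5 uses the oddness of the flows only through the evenness of $g$. It does not require the solutions to share this symmetry, which is why complex data are allowed. For the NLS flow $g$ is not even, and we make no claim about it. Data with a rapid phase $e^{iS/\epsilon}$ also lie outside (1.2).

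In two respects our conclusions are weaker than those that [EJLM] draws for its reflectionless solutions. The densities beyond $|u^\epsilon|^2$ and $u^\epsilon$ converge here as distributions in space and time, not at each fixed time. Under (1.2) alone this cannot be improved, since the energy density need not converge even at $\mathbf t=0$. Also, outside the setting of Theorem 4.6 we obtain only the $x$-derivatives of the higher fluxes. This still suffices to pass to the limit in their conservation laws.

We do not know whether the $L^3$ hypothesis can be dropped, or what the weak limit of $u^\epsilon$ itself is for complex data.

## References

[AG] D.H. Armitage and S.J. Gardiner, *Classical Potential Theory*, Springer, London, 2001.

[BJM] R.J. Buckingham, R.M. Jenkins, and P.D. Miller, *Suleimanov-Talanov Self-Focusing and the Hierarchy of the Focusing Nonlinear Schrödinger Equation*, arXiv:2507.01393.

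[BM] D. Bilman and P.D. Miller, *A Robust Inverse Scattering Transform for the Focusing Nonlinear Schrödinger Equation*, Comm. Pure Appl. Math. **72** (2019), 1722–1805.

[CS] W. Craig and B. Simon, *Subharmonicity of the Lyaponov Index*, Duke Math. J. **50** (1983), 551–560.

[EHS] G.A. El, M.A. Hoefer, and M. Shearer, *Dispersive and Diffusive-Dispersive Shock Waves for Nonconvex Conservation Laws*, SIAM Review **59** (2017), 3–61.

[EJLM] N.M. Ercolani, S. Jin, C.D. Levermore, and W.D. MacEvoy Jr., *The Zero-Dispersion Limit for the Odd Flows in the Focusing Zakharov-Shabat Hierarchy*, arXiv:nlin/0302003.

[FHK] S. Fujiié, N. Hatzizisis, and S. Kamvissis, *Semiclassical WKB Problem for the Non-Self-Adjoint Dirac Operator*, arXiv:2603.09204.

[FNR] H. Flaschka, A.C. Newell, and T. Ratiu, *Kac-Moody Lie Algebras and Soliton Equations II*, Physica D **9** (1983), 300–323.

[FT] L.D. Faddeev and L.A. Takhtajan, *Hamiltonian Methods in the Theory of Solitons*, Springer, Berlin, 1987.

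[G] P. Gérard, *The Zero Dispersion Limit for the Benjamin-Ono Equation on the Line*, C. R. Math. **362** (2024), 619–634.

[GM] T. Grava and A. Minakov, *On the Long-Time Asymptotic Behavior of the Modified Korteweg-de Vries Equation with Step-like Initial Data*, SIAM J. Math. Anal. **52** (2020), 5892–5993.

[H] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, Berlin, 1983.

[HD] F. Hübner and B. Doyon, *Existence and Uniqueness of Solutions to the Generalized Hydrodynamics Equation*, arXiv:2411.04922.

[HKV] B. Harrop-Griffiths, R. Killip, and M. Vişan, *Sharp Well-Posedness for the Cubic NLS and mKdV in $H^s(\mathbb R)$*, arXiv:2003.05011.

[HW] K. Hirota and J. Wittsten, *Complex Eigenvalue Splitting for the Dirac Operator*, Commun. Math. Phys. **383** (2021), 1527–1558.

[JM] R. Jenkins and K.D.T.-R. McLaughlin, *The Semiclassical Limit of Focusing NLS for a Family of Non-Analytic Initial Data*, arXiv:1106.1699.

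[KMM] S. Kamvissis, K.D.T.-R. McLaughlin, and P.D. Miller, *Semiclassical Soliton Ensembles for the Focusing Nonlinear Schrödinger Equation*, Annals of Mathematics Studies **154**, Princeton University Press, 2003.

[LL] P.D. Lax and C.D. Levermore, *The Small Dispersion Limit of the Korteweg-de Vries Equation I, II, III*, Comm. Pure Appl. Math. **36** (1983), 253–290, 571–593, 809–829.

[M] T.R. Marchant, *Undular Bores and the Initial-Boundary Value Problem for the Modified Korteweg-de Vries Equation*, Wave Motion **45** (2008), 540–555.

[QR] J. Quastel and C.A. Rodriguez, *Hydrodynamic Large Deviations for the Airy Lines and the Zero Dispersion Limit of the Kadomtsev-Petviashvili Equation*, arXiv:2612.23660.

[TVZ] A. Tovbis, S. Venakides, and X. Zhou, *On Semiclassical (Zero Dispersion Limit) Solutions of the Focusing Nonlinear Schrödinger Equation*, Comm. Pure Appl. Math. **57** (2004), 877–985.

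[W] G.B. Whitham, *Non-linear Dispersive Waves*, Proc. Royal Soc. London Ser. A **283** (1965), 238–261.

[Z] X. Zhou, *Direct and Inverse Scattering Transforms with Arbitrary Spectral Singularities*, Comm. Pure Appl. Math. **42** (1989), 895–938.

[ZS] V.E. Zakharov and A.B. Shabat, *Exact Theory of Two-dimensional Self-focusing and One-dimensional Self-modulation of Waves in Nonlinear Media*, Sov. Phys. JETP **34** (1972), 62–69.
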